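\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\re}{\mathfrak{Re}\,}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Stability of Rayleigh--Jeans equilibria without isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the wave kinetic equation of the three-dimensional cubic
Schr\"odinger equation near its Rayleigh--Jeans equilibria, with no frequency
cutoff and no symmetry assumption. We prove asymptotic stability, at an
exponential rate, under small perturbations which decay like $|\xi|^{-s}$, for
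any $s>3$. The perturbation may depend on a periodic space variable. The
threshold $s>3$ is sharp. We also show that large homogeneous solutions either
relax exponentially or are unbounded.
\end{abstract}

\section{Introduction}

The aim of this article is to decide for which perturbations the thermodynamic
equilibria of Schr\"odinger wave turbulence are stable. We first recall the
model.

\subsection{Presentation of the equation}

On a flat torus $\TT^3$, the wave kinetic equation is
\begin{equation}\tag{WKE}\label{WKE}
\left\{\begin{array}{l}
\partial_t n+2\xi\cdot\nabla_x n=\mathcal C(n),\qquad (x,\xi)\in\TT^3\times\RR^3,\\[1mm]
\displaystyle \mathcal C(n)(\xi)=\int n_0n_1n_2n_3
\Big(\frac1{n_0}-\frac1{n_1}+\frac1{n_2}-\frac1{n_3}\Big)\,d\Sigma_\xi .
\end{array}\right.
\end{equation}
Here $\xi_0=\xi$, $n_j=n(t,x,\xi_j)$, and
$$
d\Sigma_\xi=\delta(\xi_1-\xi_2+\xi_3-\xi)\,
\delta(|\xi_1|^2-|\xi_2|^2+|\xi_3|^2-|\xi|^2)\,d\xi_1\,d\xi_2\,d\xi_3 .
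$$
Solutions independent of $x$ are called \emph{homogeneous}, and solutions
radial in $\xi$ are called \emph{isotropic}. The homogeneous equation was
derived from the cubic Schr\"odinger equation in \cite{DH}.

The equilibria are the Rayleigh--Jeans spectra $T/(\mu+|\xi-\xi_*|^2)$, with
$T,\mu>0$. A Galilean transformation and a scaling, which only changes the
torus, reduce them to $R=R_1$, where
$$
R_\mu(\xi)=\frac1{\mu+|\xi|^2}.
$$
Their mass is infinite, but $\int (R_\mu-R)\,d\xi=2\pi^2(1-\sqrt\mu)$.

Local well-posedness of the homogeneous equation in $L^{\infty,s}$, $s>2$, is
due to Germain, Ionescu and Tran \cite{GIT}. The equilibria lie just outside
these spaces. Menegaki \cite{M} proved their stability in the presence of a
frequency cutoff. The closest earlier result is that of Escobedo and Menegaki
\cite{EM2}, who removed the cutoff for homogeneous and isotropic solutions.
Isotropy is also assumed in the work on condensation \cite{EV}, on singular
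equilibria \cite{EM1}, and on Kolmogorov--Zakharov spectra \cite{CDG,W}. The
inhomogeneous equation was treated near vacuum in \cite{A}. For the
one-dimensional kinetic FPU equation, stability of equilibria is known
\cite{GLM,MX}.

\subsection{Results}

We remove both isotropy and homogeneity, and we find the optimal decay
assumption. Let $3<s<4$, and suppose that the datum is $\varepsilon$-close to
$R$ in $L^{\infty,s}$, with an absolutely convergent Fourier series in $x$.
Theorem~\ref{stab} gives a global solution such that
$$
|n(t,x,\xi)-R_\mu(\xi)|\lesssim \varepsilon\, e^{-ct}\jp{\xi}^{-s},
$$
where $\mu$ is determined by the mass of the perturbation. Faster decaying
perturbations are of course covered as well.

Theorem~\ref{large} concerns large homogeneous solutions, again without
isotropy: if $n/R$ stays bounded, then $n$ converges exponentially to an
equilibrium. It follows that stability fails in $L^{\infty,s}$ for
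$2\le s\le3$ (Corollary~\ref{sharp}).

\subsubsection{The method}

The measure $d\Sigma_\xi$ also defines the continuous resonant equation, whose
trilinear operator is the first term of $\mathcal C$. Buckmaster, Germain, Hani
and Shatah \cite[Proposition 5]{BGHS} bounded this operator on
$L^{\infty,s}(\RR^d)$, for $s>d-1$, by fibering the resonant manifold into
spheres and integrating the weights over them. We use their idea at the
excluded endpoint $s=d-1=2$, where the weight is the equilibrium itself and the
integrals can be computed exactly.

At this endpoint the linearized operator is not a compact perturbation of a
multiplier: it becomes scale invariant at high frequency. The heart of the proof
is the positivity of its Mellin symbol, on every spherical harmonic and in the
whole strip corresponding to $3<s<4$ (Proposition~\ref{symbol}). Positivity
follows from a sign for degrees $0$ and $1$. For higher degrees it comes from
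the fact that the smallest of four resonant frequencies is nearly independent
in direction from the other three.

The use of Mellin symbols on spherical harmonics goes back to Balk and Zakharov
\cite{BZ}. The treatment of transport follows the scheme of Vidav \cite{V} and
Ukai \cite{U}, and the Wiener algebra in $x$ is used as in \cite{DLSS}.

\subsection{Notations}

We set $\jp\xi=(1+|\xi|^2)^{1/2}$, $\sigma_j=(-1)^j$ and $f_j=f(\xi_j)$. The
Legendre polynomials are denoted by $P_\ell$. The Fourier coefficients in $x$
are $\widehat F(p,\xi)$, with $p$ in the dual lattice, and $dx$ has total mass
one. We use the norms
$$
\|f\|_{L^{\infty,s}}=\|\jp\xi^sf\|_{L^\infty},\qquad
\|F\|_{\mathcal A^s}=\sum_p\|\widehat F(p,\cdot)\|_{L^{\infty,s}},
$$
and we write $X_\alpha=L^{\infty,-\alpha}$. Finally $\HH=L^2(R^2d\xi)$, with
scalar product $(\cdot,\cdot)$. Note that $X_\alpha\subset\HH$ if
$\alpha<\frac12$, and that $(h,\phi)$ makes sense on $X_\alpha\times X_\beta$
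if $\alpha+\beta<1$.

\section{Structure of the equation}

\subsection{The perturbation}

Write $n=R+R^2h=Rg$, so that $g=1+Rh$ and
$\|n-R\|_{L^{\infty,s}}=\|h\|_{X_{4-s}}$. Since $\frac1n=\frac1R-\frac hg$ and
$\sum_j\sigma_j/R(\xi_j)=0$ on the resonant manifold, \eqref{WKE} becomes
\begin{equation}\label{eqh}
\partial_th+2\xi\cdot\nabla_xh
=-\int\sum_{j=0}^3\sigma_jh_j\prod_{i\neq j}g_i\;dm_\xi=-Lh+\mathcal N(h),
\end{equation}
where
$$
dm_\xi=\frac{R(\xi_1)R(\xi_2)R(\xi_3)}{R(\xi)}\,d\Sigma_\xi,\qquad
Lh=\int\sum_{j=0}^3\sigma_jh_j\,dm_\xi=\nu h-Kh,\qquad \nu=\int dm_\xi .
$$
The measure $R^2d\xi\,dm_\xi$ is invariant under $\xi_0\leftrightarrow\xi_2$,
under $\xi_1\leftrightarrow\xi_3$, and under
$(\xi_0,\xi_2)\leftrightarrow(\xi_1,\xi_3)$. Hence, whenever the integrals
converge absolutely,
\begin{equation}\label{dirichlet}
(Lh,\phi)=\frac14\iint\Big(\sum\sigma_jh_j\Big)
\overline{\Big(\sum\sigma_j\phi_j\Big)}R^2\,d\xi\,dm_\xi,
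\qquad (Lh,1)=(\mathcal N(h),1)=0 .
\end{equation}
By Proposition~\ref{bounds} below, the first identity holds on $\HH\times\HH$
and on $X_\alpha\times X_\beta$ for $\alpha,\beta\ge0$, $\alpha+\beta<1$. The
other two hold on $X_\alpha$ for $0\le\alpha<1$.

A locally integrable function with $\sum\sigma_jh_j=0$ almost everywhere is a
combination of $1$, the coordinates of $\xi$, and $|\xi|^2$
\cite[Section 3.1]{CIP}. Among these only the constants belong to $\HH$. Thus
\begin{equation}\label{kernel}
(Lh,h)\geq0\quad\mbox{for $h\in\HH$, with equality only if $h$ is constant.}
\end{equation}

\subsection{Integration over the resonant manifold}

For $\xi,\eta\in\RR^3$, let $D=|\xi-\eta|$, $S=|\xi+\eta|$ and
$u=(\xi-\eta)/D$. There are two fibrations.
\begin{itemize}
\item If $\xi_1=\eta$ is fixed, then $\xi_3=\xi+w$ and $\xi_2=\eta+w$ with
$w\perp u$, and $d\Sigma_\xi=\frac1{2D}\,dw\,d\eta$.
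\item If $\xi_2=\eta$ is fixed, then
$\xi_{1},\xi_3=\frac{\xi+\eta}2\pm\frac D2\omega$ with $\omega\in\mathbb S^2$,
and $d\Sigma_\xi=\frac D8\,d\omega\,d\eta$.
\end{itemize}
Let $k_\mu(\xi,\eta)$ be the integral of $R_\mu(\xi_2)R_\mu(\xi_3)$ over the
first fiber, and $\tilde k_\mu(\xi,\eta)$ that of $R_\mu(\xi_1)R_\mu(\xi_3)$
over the second. Partial fractions give
\begin{equation}\label{kernels}
\begin{aligned}
k_\mu&=\frac{\pi}{2D(|\xi|^2-|\eta|^2)}
\log\frac{\mu+(\xi\cdot u)^2}{\mu+(\eta\cdot u)^2},\\
\tilde k_\mu&=\frac{\pi}{S(2\mu+|\xi|^2+|\eta|^2)}
\log\frac{4\mu+(S+D)^2}{4\mu+(S-D)^2}.
\end{aligned}
\end{equation}
These kernels are positive and symmetric, they decrease with $\mu\ge0$, and
$$
Kh(\xi)=R(\xi)^{-1}\int(2k_1-\tilde k_1)(\xi,\eta)R(\eta)h(\eta)\,d\eta .
$$
For $\mu=0$ they are homogeneous of degree $-3$. If $|\xi|=1$,
$|\eta|=\rho<1$ and $\xi\cdot\eta=\rho c$, then
\begin{equation}\label{k0}
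k_0=\pi\Big[\frac{\log(1/\rho)}{(1-\rho^2)D}+A\Big],\qquad
\tilde k_0=2\pi\Big[\frac{\log(1/\rho)}{(1+\rho^2)S}+B\Big],
\end{equation}
where $D^2=1+\rho^2-2\rho c$, $S^2=1+\rho^2+2\rho c$, and
$$
A=\frac{\log(1/|v|)}{(1-\rho^2)D},\quad v=\frac{\rho-c}{1-\rho c},\qquad
B=\frac{1}{(1+\rho^2)S}\log\frac{(S+D)^2}{4|c|}.
$$
Since $SD\ge1-\rho^2$, we have $S+D\geq2$. In particular $A,B\geq0$. We will
often use
\begin{equation}\label{legendre}
\int_{-1}^1\frac{P_\ell(c)}D\,dc=(-1)^\ell\int_{-1}^1\frac{P_\ell(c)}S\,dc
=\frac{2\rho^\ell}{2\ell+1}.
\end{equation}

\begin{lemma}\label{fibers}
\begin{itemize}
\item[(i)] There holds
$$
a(\rho):=\int_{-1}^1A\,dc=\frac{2\arcsin\rho}{\rho\sqrt{1-\rho^2}},\qquad
b(\rho):=\int_{-1}^1B\,dc=\frac{2\operatorname{arsinh}\rho}{\rho\sqrt{1+\rho^2}}.
$$
\item[(ii)] Let $y_j=|\xi_j|^2$ and $\mathcal O=\{y_1>y_0,\ y_3>y_0\}$. If $Y$
is a spherical harmonic of degree $\ell$ and $j\in\{1,2,3\}$, then
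$$
\int_{\mathcal O}\Phi(y_1,y_3)\,Y\Big(\frac{\xi_j}{|\xi_j|}\Big)d\Sigma_\xi
=\frac{\pi^2(-\sigma_j)^\ell}{2\ell+1}\,Y\Big(\frac{\xi}{|\xi|}\Big)
\iint_{\mathcal O}\Phi\,\Big(\frac{y_0}{y_j}\Big)^{\ell/2}dy_1\,dy_3 .
$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) The map $c\mapsto v$ is an involution of $[-1,1]$, with
\begin{equation}\label{mobius}
|dc|=\frac{1-\rho^2}{(1-\rho v)^2}\,|dv|,\qquad
D^2=(1-\rho^2)\frac{1+\rho v}{1-\rho v}.
\end{equation}
Therefore
$a=2(1-\rho^2)^{-1/2}\int_0^1(1-\rho^2v^2)^{-3/2}\log\frac1v\,dv$, and we
integrate by parts. For $b$, set $\tan\psi=\frac{S-D}{S+D}$. Then
$$
\int_{-1}^1\log\frac{S+D}{|S-D|}\,\frac{dc}S
=\frac{2\sqrt{1+\rho^2}}\rho\int_0^{\arctan\rho}\cos\psi\,\log\cot\psi\,d\psi
=2\log\frac1\rho+\frac{2\sqrt{1+\rho^2}}\rho\operatorname{arsinh}\rho .
$$
The left side is $2\log\frac1\rho+(1+\rho^2)b$, by \eqref{legendre}.

(ii) On the first fiber, $y_3$ takes all values above $(\xi\cdot u)^2\le y_0$,
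and the measure projects to $\frac\pi{2D}\,dy_3\,d\xi_1$. On the second fiber,
$y_1$ is uniformly distributed in an interval of length $SD\geq y_2-y_0$
centered at $\frac{y_0+y_2}2$. This interval contains $(y_0,y_2)$, and the
measure projects to $\frac\pi{2S}\,dy_1\,d\xi_2$. It remains to apply the
Funk--Hecke formula and \eqref{legendre}.
\end{proof}

\subsection{Boundedness and compactness}

Given $\xi$, put $\lambda=\jp\xi$, $\theta=\xi/\lambda$ and
$\mu=\lambda^{-2}=1-|\theta|^2$. Define
$$
q_\theta(\eta)=k_\mu(\theta,\eta)R_\mu(\eta)^{1-\alpha/2},\qquad
\tilde q_\theta(\eta)=\tilde k_\mu(\theta,\eta)R_\mu(\eta)^{1-\alpha/2}.
$$
These formulas make sense on the closed ball $|\theta|\le1$. By scaling, if
$h=\jp\cdot^\alpha H$, then
\begin{equation}\label{rescaled}
\jp\xi^{-\alpha}Kh(\xi)=\int(2q_\theta-\tilde q_\theta)(\eta)H(\lambda\eta)\,d\eta .
\end{equation}

\begin{proposition}\label{bounds}
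Let $0\le\alpha<1$.
\begin{itemize}
\item[(i)] The maps $\theta\mapsto q_\theta,\tilde q_\theta$ are continuous from
the closed unit ball to $L^1(\RR^3)$.
\item[(ii)] We have $0<\nu_*\le\nu\le C$, and $\nu(\xi)$ tends to a limit
$\nu_\infty$ as $|\xi|\to\infty$. Moreover
$\int\jp{\xi_j}^\alpha dm_\xi\lesssim\jp\xi^\alpha$ for each $j$.
\item[(iii)] Let $F$ be $\nu$, or $\jp\cdot^{-\alpha}Kh$ with
$\|h\|_{X_\alpha}\le1$. The functions $F$ are equicontinuous on compact subsets
of $\RR^3$. The functions $F(\lambda\,\cdot)$, $\lambda\geq1$, are
equicontinuous on compact subsets of $\RR^3\setminus\{0\}$.
\item[(iv)] The norm of $(k_\mu+\tilde k_\mu)(\theta,\cdot)$ in $L^2(|\eta|>N)$
is bounded for $N\ge4$ and tends to $0$ as $N\to\infty$, uniformly in $\theta$.
\end{itemize}
\end{proposition}

\begin{proof}
By symmetry and homogeneity, for $|\xi|=1$,
$$
\int k_0(\xi,\eta)|\eta|^{\alpha-2}d\eta
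=2\pi\int_0^1(\rho^\alpha+\rho^{1-\alpha})\int_{-1}^1k_0\,dc\,d\rho .
$$
This is finite by \eqref{k0} and Lemma~\ref{fibers}, and the same is true for
$\tilde k_0$. For $\theta\ne0$ we have
$q_\theta\le k_0(\theta,\eta)|\eta|^{\alpha-2}$. For $|\theta|\le\frac12$, fix a
unit vector $\eta_*$. Then $R_\mu(\eta)\lesssim|\eta-\eta_*|^{-2}$, and the
translation invariance of $d\Sigma$ gives
$$
k_\mu(\theta,\eta)\lesssim k_0(\theta-\eta_*,\eta-\eta_*),\qquad
q_\theta\lesssim k_0(\theta-\eta_*,\eta-\eta_*)|\eta-\eta_*|^{\alpha-2}.
$$
Both majorants of $q_\theta$ are obtained from a single integrable function by
rotations, dilations and translations, so they are continuous in $\theta$ with
values in $L^1$. By \eqref{kernels}, $q_\theta(\eta)$ is continuous at any given
$\theta$ for almost every $\eta$. Generalized dominated convergence gives (i),
the proof for $\tilde q_\theta$ being identical.

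Assertion (ii) follows, since $\nu=\int q_\theta$ when $\alpha=0$. For (iii),
\eqref{rescaled} expresses $F(\lambda\xi)$ as the integral of $H(\lambda\eta)$
against
$$
\beta^{-3}(2q_{\xi/\beta}-\tilde q_{\xi/\beta})(\eta/\beta),\qquad
\beta=(\lambda^{-2}+|\xi|^2)^{1/2}.
$$
This is a continuous $L^1$-valued function of $(\xi,\lambda^{-2})\ne(0,0)$.

Finally, \eqref{k0} shows that $\|k_0+\tilde k_0\|_{L^2(dc)}\lesssim\log(1/\rho)$
for $\rho\le\frac12$. With the two majorants above, the square of the norm in
(iv) is $\lesssim\int_{N-1}^\infty r^{-4}\log^2r\,dr$.
\end{proof}

\section{The operator at infinite frequency}

Let $L_\infty$ be defined as $L$, with $R$ replaced by $R_0=|\xi|^{-2}$. It
commutes with rotations and dilations. If $Y$ is a spherical harmonic of degree
$\ell$ and $0\le\re z\le1$, then \eqref{k0} and \eqref{legendre} give
$L_\infty(|\xi|^zY)=4\pi^2\Lambda_\ell(z)|\xi|^zY$, where
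$$
\Lambda_\ell(z)=\frac{\nu_\infty}{4\pi^2}
-\int_0^1(\rho^z+\rho^{1-z})\kappa_\ell(\rho)\,d\rho,\qquad
\kappa_\ell=\kappa_\ell^*+\int_{-1}^1P_\ell\,(A-B)\,dc,
$$
and
$$
\kappa_\ell^*=\frac{2\rho^\ell\log(1/\rho)}{2\ell+1}
\Big(\frac1{1-\rho^2}-\frac{(-1)^\ell}{1+\rho^2}\Big)>0 .
$$

\begin{proposition}\label{symbol}
For all $\ell\ge0$ and $0<\re z<1$, we have $\re\Lambda_\ell(z)>0$.
\end{proposition}

\begin{proof}
Write $z=\alpha+i\tau$. Recall that $a=2\sum_{j\ge0}c_j\rho^{2j}$ and
$b=2\sum_{j\ge0}(-1)^jc_j\rho^{2j}$, where $c_j=\frac{(2j)!!}{(2j+1)!!}$ is the
decreasing sequence $1,\frac23,\frac8{15},\dots$ Hence
\begin{equation}\label{ab}
0\le a-b\le\frac83\,\frac{\rho^2}{1-\rho^4},\qquad
a+b-4\le\frac{32}{15}\,\frac{\rho^4}{1-\rho^4}.
\end{equation}

\noindent\underline{Step 1: degrees $0$ and $1$.}
By \eqref{ab}, $\kappa_0>0$. For $c>0$ we have $D(c)\le D(-c)$ and
$|v(c)|\le|v(-c)|$, so $A(c)\ge A(-c)$. Also $B(c)\le B(-c)$, because $S+D$ is
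even in $c$. Thus $\kappa_1>0$. Since $L_\infty$ annihilates $1$ and $\xi$,
$$
\frac{\nu_\infty}{4\pi^2}=\int_0^1(1+\rho)\kappa_0\,d\rho
=\int_0^1(1+\rho)\kappa_1\,d\rho .
$$
The claim for $\ell=0,1$ follows from $\rho^\alpha+\rho^{1-\alpha}<1+\rho$.

\noindent\underline{Step 2: the middle line.}
Let $\ell\geq2$, $z=\frac12+i\tau$, and $h=|\xi|^zY$ with
$\|Y\|_{L^2(\mathbb S^2)}=1$. Then
$$
4\pi^2\Lambda_\ell(z)=\iint_{1<|\xi_0|<e}\overline{h_0}\,\sum\sigma_jh_j\,
\frac{d\xi\,d\Sigma_\xi}{y_0y_1y_2y_3}.
$$
The measure being integrated is dilation invariant. We may therefore replace the
domain by $\{1<\min_j|\xi_j|<e\}$, another fundamental domain for dilation by
$e$. We symmetrize as in \eqref{dirichlet}. The four possible positions of the
smallest frequency contribute equally, so
$$
4\pi^2\Lambda_\ell(z)=\int_{\mathbb S^2}\int_{\mathcal O}
\Big|\sum\sigma_jh_j\Big|^2\frac{d\Sigma_\xi}{y_1y_2y_3}\,d\xi .
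$$
With $y_2=y_1+y_3-1$, set
$$
I(\gamma)=\iint_{y_1,y_3>1}\frac{y_1^{-\gamma}+y_2^{-\gamma}+y_3^{-\gamma}}{y_1y_2y_3}\,dy_1dy_3
=2\int_1^\infty\frac{\log y}{y^{1+\gamma}}\Big(\frac1{y-1}+\frac1{y+1}\Big)dy .
$$
Then $I(0)=\frac{\pi^2}2$ and $I(1)=\frac{\pi^2}6$. The function $I$ is
decreasing, and H\"older's inequality gives $I(\frac34)\le3^{1/4}\frac{\pi^2}6$.
By Lemma~\ref{fibers}, the inner measure has mass $\frac{\pi^4}6$, and
$$
\Big|\int_{\mathcal O}\sum\sigma_jh_j\,\frac{d\Sigma_\xi}{y_1y_2y_3}\Big|
\ge\pi^2\Big(\frac{\pi^2}6-\frac{I(\frac\ell2-\frac14)}{2\ell+1}\Big)|Y(\xi)| .
$$
The Cauchy--Schwarz inequality now yields
\begin{equation}\label{middle}
\begin{aligned}
\Lambda_2(\tfrac12+i\tau)&\ge\frac{\pi^2}{24}\Big(1-\frac{3^{1/4}}5\Big)^2>0.22,\\
\Lambda_\ell(\tfrac12+i\tau)&\ge\frac{\pi^2}{24}\Big(\frac67\Big)^2>0.30\qquad(\ell\ge3).
\end{aligned}
\end{equation}

\noindent\underline{Step 3: cancellation between the two fibrations.}
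Let $c_*=\rho/(1+\sqrt{1-\rho^2})$ be the fixed point of $c\mapsto v$. If
$c\geq c_*$, then $|v|\le c$ and $D\le S$. If $c\le c_*$, then $v\ge c_*$ and
$|c|\le v$, so that $D(c),S(c)\le S(v)$. Consequently
$$
\min(A,B)\ge\frac{\log(1/c)}{(1+\rho^2)S(c)}\quad(c\geq c_*),\qquad
\min(A,B)\ge\frac{\log(1/v)}{(1+\rho^2)S(v)}\quad(c\le c_*).
$$
We integrate, using \eqref{mobius} in the second region. Since
$$
1+\frac{1-\rho^2}{(1-\rho v)^2}\geq1+(1-\rho^2)(1+2\rho v)
\ge2(1-\rho^2)\Big(1+\rho v+\frac{\rho^2}2\Big)\ge2(1-\rho^2)S(v),
$$
we obtain
$$
\int_{-1}^1\min(A,B)\,dc\ge2\,\frac{1-\rho^2}{1+\rho^2}
\Big[1-c_*\Big(1+\log\frac1{c_*}\Big)\Big].
$$
Observe that $\frac\rho2\le c_*\le\frac\rho2(1+\rho^2)$ and
$\frac{8\rho^2}{1+\rho^2}\le8\rho^2-4\rho^4$. From $|A-B|=A+B-2\min(A,B)$ and
\eqref{ab}, we deduce
\begin{equation}\label{L1}
\int_{-1}^1|A-B|\,dc\le\frac{32}{15}\frac{\rho^4}{1-\rho^4}+8\rho^2-4\rho^4
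+2(\rho-\rho^3)\Big(1+\log\frac2\rho\Big).
\end{equation}

\noindent\underline{Step 4: leaving the middle line.}
Write $[f]=\int_0^1(1-\sqrt\rho)^2f(\rho)\,d\rho$. We have
$\re(\rho^z+\rho^{1-z})=(\rho^\alpha+\rho^{1-\alpha})\cos(\tau\log\rho)$ and
$0\le\rho^\alpha+\rho^{1-\alpha}-2\sqrt\rho\le(1-\sqrt\rho)^2$. Therefore
\begin{equation}\label{shift}
\re\Lambda_\ell(\alpha+i\tau)\ge\Lambda_\ell(\tfrac12+i\tau)-\big[|\kappa_\ell|\big].
\end{equation}
The required integrals are elementary:
$$
[\rho^\gamma]=\frac1{(\gamma+1)(\gamma+2)(2\gamma+3)},\qquad
\Big[\rho^\gamma\log\frac1\rho\Big]=\frac1{(\gamma+1)^2}-\frac8{(2\gamma+3)^2}+\frac1{(\gamma+2)^2}.
$$
Since $[\rho^\gamma]\le\frac12(\gamma+1)^{-3}$, which is convex in $\gamma$,
summing a geometric series gives
$$
\Big[\frac{\rho^\gamma}{1-\rho^4}\Big]\le[\rho^\gamma]+\frac1{16(\gamma+3)^2}.
$$
This is less than $0.0145$ for $\gamma=2$, and less than $0.00431$ for
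$\gamma=4$. The four terms of \eqref{L1} thus give
$$
\Big[\int|A-B|\,dc\Big]\le0.0092+0.0953-0.0121+0.1689<0.262 .
$$
By \eqref{ab}, $[a-b]<0.039$. For $\ell\geq2$ we have
$\kappa_\ell^*\le\frac45\frac{\rho^3\log(1/\rho)}{1-\rho^4}\le\frac4{5e}\frac{\rho^2}{1-\rho^4}$,
so $[\kappa_\ell^*]<0.005$. Using $|P_2-\frac14|\le\frac34$ and
$|P_\ell|\le1$, we conclude that
$$
\big[|\kappa_2|\big]<\tfrac34(0.262)+\tfrac14(0.039)+0.005<0.212,\qquad
\big[|\kappa_\ell|\big]<0.267\quad(\ell\ge3).
$$
Together with \eqref{middle} and \eqref{shift}, this completes the proof.
\end{proof}

\begin{corollary}\label{liouville}
Let $0<\alpha<1$ and $\re\zeta\le0$. If $|h|\lesssim|\xi|^\alpha$ and
$L_\infty h=\zeta h$, then $h=0$.
\end{corollary}

\begin{proof}
For a spherical harmonic $Y$ of degree $\ell$, the function
$\phi(r)=e^{-\alpha r}\int h(e^r\omega)\overline{Y(\omega)}\,d\omega$ is bounded
on $\RR$. It solves $(\nu_\infty-\zeta)\phi-m*\phi=0$ for some
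$m\in L^1(\RR)$. The symbol of this equation is
$4\pi^2\Lambda_\ell(\alpha+i\tau)-\zeta$. It vanishes neither for
$\tau\in\RR$ nor at infinity. By Wiener's lemma,
$(\nu_\infty-\zeta)\delta-m$ has a convolution inverse which is a finite
measure, so $\phi=0$.
\end{proof}

\section{Global well-posedness and stability}

\subsection{The linearized equation}

Let $X_\alpha^0=\{h\in X_\alpha:(h,1)=0\}$. This closed subspace is invariant
under the bounded operator $L$.

\begin{proposition}[Homogeneous decay]\label{decay0}
For $0<\alpha<1$, there exists $c>0$ such that
$\|e^{-tL}\|_{X^0_\alpha\to X_\alpha^0}\lesssim e^{-ct}$. Furthermore
$(Lh,h)\gtrsim\|h\|_\HH^2$ if $h\in\HH$ and $(h,1)=0$.
\end{proposition}

\begin{proof}
We show that the spectrum of $L$ on $X_\alpha^0$ lies in $\{\re\zeta>0\}$.
Otherwise it has a boundary point $\zeta$ with $\re\zeta\le0$. Such a point is
an approximate eigenvalue: there are unit vectors $h^j\in X_\alpha^0$ with
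$(L-\zeta)h^j\to0$. The functions
$$
H^j=\jp\xi^{-\alpha}\frac{Kh^j}{\nu-\zeta}
$$
are continuous, and $H^j-\jp\xi^{-\alpha}h^j\to0$ in $L^\infty$. Choose $\xi^j$
with $|H^j(\xi^j)|\geq\frac12$. We extract subsequences freely.

Suppose that $\lambda_j=|\xi^j|\to\infty$. By Proposition~\ref{bounds}(iii),
$H^j(\lambda_j\cdot)$ converges locally uniformly on $\RR^3\setminus\{0\}$ to a
bounded function $H\ne0$. By \eqref{rescaled} and Proposition~\ref{bounds}(i),
$h=|\xi|^\alpha H$ solves $L_\infty h=\zeta h$. This contradicts
Corollary~\ref{liouville}.

So $\xi^j$ is bounded, and in the same way we find $0\ne h\in X_\alpha^0$ with
$Lh=\zeta h$. If $\alpha<\frac12$, then $h\in\HH$, which contradicts
\eqref{kernel}. The claim is thus proved for $\alpha<\frac12$.

If $\alpha\geq\frac12$, take $0<\beta<1-\alpha$. By the case just treated, every
$\psi\in X_\beta^0$ equals $(L-\bar\zeta)\phi$ for some $\phi\in X^0_\beta$.
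Then $(h,\psi)=((L-\zeta)h,\phi)=0$. Since also $(h,1)=0$, we get $h=0$, again a
contradiction.

The decay follows because $L$ is bounded. Finally, $L$ is self-adjoint on $\HH$,
and $X^0_{1/4}$ is dense in the orthogonal complement of the constants. The
decay of $e^{-tL}$ on $X_{1/4}^0$ forces the spectral measures of its elements
to be supported in $[c,\infty)$. This is the last assertion.
\end{proof}

For $p\neq0$ in the dual lattice, let $E(t)$ be multiplication by
$e^{-t(\nu+2ip\cdot\xi)}$. Define the semigroup $U_p$ on $X_\alpha$ by
$$
U_p(t)=E(t)+\int_0^tE(t-t')KU_p(t')\,dt' ,
$$
time integrals being taken in the weak-$*$ sense. It solves
$\partial_th+2ip\cdot\xi\,h+Lh=0$, and $\|U_p(t)\|\le e^{\|K\|t}$.

\begin{proposition}[Inhomogeneous decay]\label{decay1}
For $0<\alpha<1$, there exists $c>0$ such that
$\|U_p(t)\|_{X_\alpha\to X_\alpha}\lesssim e^{-ct}$, uniformly in $p\neq0$.
\end{proposition}

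\begin{proof}
Fix $T$ with $(1+T\|K\|)e^{-\nu_*T}\le\frac14$. Iterating Duhamel's formula, we
see that $U_p(T)$ is the sum of an operator of norm at most $\frac14$ and of
$$
V_p=\iint_{0<t'<t<T}E(T-t)\,KE(t-t')K\,U_p(t')\,dt'\,dt .
$$
Let $\|h\|_{X_\alpha}\le1$ and $0\le t\le T$. By \eqref{rescaled},
$\jp\xi^{-\alpha}KE(t)Kh(\xi)$ is the Fourier transform, at the point
$2t\lambda p$, of
$$
\eta\mapsto(2q_\theta-\tilde q_\theta)(\eta)\,e^{-t\nu(\lambda\eta)}
\jp{\lambda\eta}^{-\alpha}Kh(\lambda\eta).
$$
By Proposition~\ref{bounds}, these functions form a relatively compact subset
of $L^1$. The Riemann--Lebesgue lemma holds uniformly on such a set. Thus there
is a bounded function $\omega$, vanishing at infinity, with
$$
|KE(t)Kh(\xi)|\le\jp\xi^\alpha\,\omega\big(t|p|\jp\xi\big).
$$
In particular $\|V_p\|\to0$ as $|p|\to\infty$, so $\|U_p(T)\|\le\frac12$ for all
but finitely many $p$.

It remains to prove that $U_p(T)$ has spectral radius less than $1$ for each
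fixed $p\neq0$. The functions $\jp\xi^{-\alpha}V_ph$ tend to $0$ at infinity
uniformly, and are locally equicontinuous. Hence $V_p$ is compact, and $U_p(T)$
has essential spectral radius at most $\frac14$.

If its spectral radius were at least $1$, it would have an eigenvalue of modulus
at least $1$, with a finite-dimensional eigenspace. On this space $U_p(t)$ is a
continuous matrix semigroup. So there would exist $h\ne0$ and $\re\zeta\geq0$
with
$$
(\zeta+\nu+2ip\cdot\xi)h=Kh .
$$
Then $|h|\lesssim\jp\xi^\alpha\jp{p\cdot\xi}^{-1}$. As $\alpha<1$, this implies
$h\in\HH$. Multiplying by $R^2\bar h$, taking the real part and integrating, we
find $\re\zeta\,\|h\|_\HH^2+(Lh,h)=0$. By \eqref{kernel}, $h$ is constant. But
then $(\zeta+2ip\cdot\xi)h=0$, so $h=0$.
\end{proof}

\subsection{The nonlinear equation}

Solutions of \eqref{WKE} are understood as solutions of the Duhamel formulation
of \eqref{eqh}.

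\begin{theorem}\label{stab}
Let $3<s<4$. There exist $\varepsilon_0,c,C>0$ such that the following holds.
Let $n^{in}$ be real-valued, with
$\varepsilon=\|n^{in}-R\|_{\mathcal A^s}\le\varepsilon_0$, and define $\mu>0$ by
$$
2\pi^2(1-\sqrt\mu)=\iint(n^{in}-R)\,dx\,d\xi .
$$
Then \eqref{WKE} has a unique solution with datum $n^{in}$ such that
$\|n(t)-R\|_{\mathcal A^s}$ is locally bounded on $[0,\infty)$. It is positive,
and
$$
\|n(t)-R_\mu\|_{\mathcal A^s}\le C\varepsilon\,e^{-ct}\qquad\mbox{for all }t\geq0 .
$$
\end{theorem}

\begin{proof}
Let $\alpha=4-s$, and let $\|\cdot\|$ be the norm of $\mathcal A^{-\alpha}$.
Each term of $\mathcal N(h)$ is the integral against $dm_\xi$ of some $h_j$,
multiplied by one, two or three factors $(Rh)_i$. We have
$\|Rh\|_{L^\infty}\le\|h\|_{X_\alpha}$, and products in $x$ are convolutions in
$p$. Proposition~\ref{bounds}(ii) therefore gives, on bounded sets,
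\begin{equation}\label{lip}
\|\mathcal N(h)-\mathcal N(h')\|\lesssim(\|h\|+\|h'\|)\,\|h-h'\| .
\end{equation}
Uniqueness follows by Gronwall's lemma.

Since $s>3$, we have $|\mu-1|\lesssim\varepsilon$. The function
$h^\infty=R^{-2}(R_\mu-R)=(1-\mu)R_\mu/R$ is a stationary solution of
\eqref{eqh}, of norm $O(\varepsilon)$. We look for $h=h^\infty+f$, with
$$
f(t)=U(t)f^{in}+\int_0^tU(t-t')
\big[\mathcal N(h^\infty+f(t'))-\mathcal N(h^\infty)\big]\,dt' .
$$
Here $U(t)$ acts as $U_p(t)$ on the mode $p\neq0$, and as $e^{-tL}$ on the zero
mode. The zero mode of $f^{in}$ lies in $X_\alpha^0$ by the choice of $\mu$, and
so does that of the bracket, by \eqref{dirichlet}. On such functions,
Propositions~\ref{decay0} and~\ref{decay1} give $\|U(t)\|\lesssim e^{-2ct}$ for
some $c>0$.

By \eqref{lip}, the right side is a contraction on the set
$\{\sup_te^{ct}\|f(t)\|\le C\varepsilon\}$, for $C$ large and $\varepsilon_0$
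small. The fixed point is real-valued, and $n=R(1+Rh)>0$ because
$|Rh|\lesssim\varepsilon$.
\end{proof}

\section{Large data}

\subsection{An alternative for homogeneous solutions}

For homogeneous data, \eqref{eqh} is an ordinary differential equation in
$X_\alpha$. It has a unique maximal solution, on an interval $[0,T_*)$, and
$\int(n-R)\,d\xi$ is conserved.

\begin{theorem}\label{large}
Let $\frac72<s<4$, and let $n^{in}$ be homogeneous, with
$n^{in}-R\in L^{\infty,s}$ and $\inf n^{in}/R>0$. Then one of the following
holds.
\begin{itemize}
\item[(i)] $\sup_{t<T_*}\|n(t)/R\|_{L^\infty}=\infty$.
\item[(ii)] $T_*=\infty$, and there exist $\mu,c>0$ such that
$$
\int(n^{in}-R)\,d\xi=2\pi^2(1-\sqrt\mu),\qquad
\|n(t)/R_\mu-1\|_{L^2}\lesssim e^{-ct}.
$$
\end{itemize}
\end{theorem}

\begin{proof}
Let $\alpha=4-s<\frac12$, and suppose that $|g|\le M$ on $[0,T_*)$. Constants
below may depend on $M$ and on the datum, but not on $t$.

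\noindent\underline{Step 1: entropy.}
By \eqref{eqh}, $\|\partial_th\|_{X_\alpha}\lesssim\|h\|_{X_\alpha}$, so
$T_*=\infty$. Separating the term $j=0$ in \eqref{eqh} gives
\begin{equation}\label{eqg}
\partial_tg=G\,(1-g)-\Gamma g,
\end{equation}
where
$$
G=\int g_1g_2g_3\,dm_\xi,\qquad
\Gamma=R\int\sum_{j=1}^3\sigma_jh_j\prod_{i\neq0,j}g_i\,dm_\xi .
$$
Both $G$ and $\Gamma$ are bounded on bounded time intervals, and $G\ge0$ as long
as $g\geq0$. Hence $\inf g(t)>0$ for every $t$.

Let $w=\frac1R-\frac1n=\frac hg$, which belongs to $\HH$. Symmetrization gives
\begin{equation}\label{entropy}
\frac d{dt}\int(g-1-\log g)\,d\xi=-\mathcal D,\qquad
\mathcal D=\frac14\iint g_0g_1g_2g_3\Big(\sum\sigma_jw_j\Big)^2R^2\,d\xi\,dm_\xi .
\end{equation}
Since $g\le M$, it follows that $\|g-1\|_{L^2}\lesssim1$ and
$\int_0^\infty\mathcal D\,dt<\infty$.

\noindent\underline{Step 2: a uniform lower bound.}
In the variables of \eqref{rescaled}, with $\mu=\jp\xi^{-2}$,
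$$
|\Gamma(\xi)|\le M^2\int(2k_\mu+\tilde k_\mu)(\theta,\eta)\,|g(\lambda\eta)-1|\,d\eta\lesssim1 .
$$
Indeed, we use Proposition~\ref{bounds}(i) and $g\le M$ for $|\eta|\le4$, and
Proposition~\ref{bounds}(iv) and the $L^2$ bound for $|\eta|>4$.

Next, for $N\geq4$, consider the configurations with
$|\xi_1|,|\xi_3|>N\lambda$, which also satisfy $|\xi_2|>N\lambda$. By
Lemma~\ref{fibers}(ii) with $\ell=0$, their $m_\xi$-measure is at least
$c_0N^{-2}$, with $c_0$ absolute. The set $Z=\{g<\frac12\}$ has bounded Lebesgue
measure. So those among these configurations for which one of
$\xi_1,\xi_2,\xi_3$ lies in $Z$ have measure at most
$$
N^{-2}\,\|(2k_\mu+\tilde k_\mu)(\theta,\cdot)\|_{L^2(|\eta|>N)}\,|Z|^{1/2}=o(N^{-2}),
$$
uniformly in $\xi$ and $t$. Fixing $N$ large, we get $G\gtrsim1$. Then
\eqref{eqg} gives $\partial_tg\geq c-Cg$ wherever $g\le\frac12$. Therefore
$g\gtrsim1$ for all times.

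\noindent\underline{Step 3: convergence.}
Let $\bar w$ be the orthogonal projection of $w$ on the constants in $\HH$. It
is bounded, by Steps 1 and 2. By Step 2 and Proposition~\ref{decay0},
$$
\mathcal D\gtrsim(Lw,w)\gtrsim\|w-\bar w\|_\HH^2 .
$$
Along a sequence $t_j\to\infty$, $w$ thus converges in $\HH$ and almost
everywhere to a constant, which we call $1-\mu$. Then $1/n\to\mu+|\xi|^2$, and
$g\le M$ forces $\mu\geq1/M$.

Set $\tilde w=w-(1-\mu)$, so that $n-R_\mu=nR_\mu\tilde w$ and
$nR_\mu\sim R^2$. Since $R\in L^2$, we have $n(t_j)-R_\mu\to0$ in $L^1$. By
conservation of mass, $\int(n-R_\mu)\,d\xi=0$ for all $t$. This identifies
$\mu$. It also says that $\tilde w$ has mean zero for the weight $nR_\mu$, whence
$\|\tilde w\|_\HH\lesssim\|w-\bar w\|_\HH$. Finally, the relative entropy
$$
\mathcal H=\int\Big(\frac n{R_\mu}-1-\log\frac n{R_\mu}\Big)d\xi
\sim\Big\|\frac n{R_\mu}-1\Big\|_{L^2}^2\sim\|\tilde w\|_\HH^2
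$$
satisfies $\mathcal H'=-\mathcal D$, as in \eqref{entropy}. So
$\mathcal H'\le-c\mathcal H$, which proves (ii).
\end{proof}

\subsection{Sharpness of the threshold}

\begin{corollary}\label{sharp}
Let $2\le s\le3$ and $\varepsilon>0$. There exists a nonnegative
$\phi\in C_c^\infty(\RR^3)$ with $\|\phi\|_{L^{\infty,s}}\le\varepsilon$ such
that the solution with datum $R+\phi$ satisfies
$$
\sup_{t<T_*}\|n(t)-R\|_{L^{\infty,s}}=\infty .
$$
\end{corollary}

\begin{proof}
Since $\jp\xi^{-s}$ is not integrable, we can choose $\phi$ with
$0\le\phi\le\varepsilon\jp\xi^{-s}$ and $\int\phi\geq2\pi^2$. This excludes case
(ii) of Theorem~\ref{large}. So $n/R$ is unbounded, and
$\|n/R-1\|_{L^\infty}\le\|n-R\|_{L^{\infty,s}}$.
\end{proof}

\begin{remark}
We do not decide whether $T_*$ is finite in case (i) of Theorem~\ref{large}. The
isotropic results of \cite{EV} suggest that it is, and that a condensate forms.
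\end{remark}

\end{document}
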